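# Minimizing Movement: Fixed-Parameter Tractability Beyond Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract**

Demaine, Hajiaghayi, and Marx showed that moving a few agents into a prescribed configuration at minimum cost is fixed-parameter tractable when the minimal configurations have bounded treewidth. They proved a converse for configurations with an agent on every vertex. Without this restriction, the converse would include Grohe's conjecture that subgraph isomorphism is intractable for every class of patterns of unbounded treewidth. We disprove this conjecture. For every $\varepsilon>0$, we construct a hereditary class of unbounded treewidth whose members $H$ can be detected in an arbitrary $n$-vertex graph in time $f(|V(H)|)\cdot n^{\omega+\varepsilon}$, where $\omega$ is the exponent of matrix multiplication. As a consequence, we extend the algorithm for movement problems to a strictly larger family of properties. We also prove that Grohe's conjecture holds for classes closed under taking subgraphs.

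## 1 Introduction

Suppose that a small team of robots must take up positions in a large environment, and that the positions must form a certain pattern in a communication graph. Some vertices of the pattern hold robots. Others may be empty and serve only as relays, escape routes, or witnesses that the positions are suitable. We want the cheapest way to form the pattern, and we accept a running time that is large in the size of the pattern if it is polynomial in the size of the environment. In other words, we ask for *fixed-parameter tractability* (FPT).

Demaine, Hajiaghayi, and Marx [9] introduced a general model for such *movement problems*. Their main theorem concerns properties closed under edge addition: the problem is FPT if the edge-deletion minimal patterns have bounded treewidth. They also proved W[1]-hardness when the treewidth is unbounded, under the extra hypothesis that the patterns witnessing this have a client agent on every vertex.

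Does treewidth remain the boundary without the extra hypothesis? This question contains a well-known one. For a class $\mathcal H$ of graphs, let $\mathrm{EMB}(\mathcal H)$ be the problem of deciding whether a given *pattern* $H\in\mathcal H$ is isomorphic to a subgraph of a given *host* $G$, parameterized by $|V(H)|$. This is a movement problem in which all moves are free, $H$ holds no agents, and the number of agents on one additional vertex selects the pattern. The problem $\mathrm{EMB}(\mathcal H)$ is FPT if $\mathcal H$ has bounded treewidth [14, 1]. The *embedding conjecture*, due to Grohe [10] and stated as the Dichotomy Conjecture in [4], asserts that there are no other tractable classes, and that every recursively enumerable class of unbounded treewidth is W[1]-hard.

The known results support the conjecture. Unbounded treewidth implies hardness for the colored [10], induced [5], and counting [8] versions. For the problem itself, hardness was proved for bicliques by Lin [12] and for grids and walls by Chen, Grohe, and Lin [4]. It also holds when the patterns are homomorphic cores [10], as almost all sufficiently dense graphs are [17]. To our knowledge, no tractable class of unbounded treewidth was known.

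In this paper, we show that the embedding conjecture is false, and hence that treewidth is not the boundary for movement problems. Our patterns consist of a tree and many very long paths, and they have two properties. First, they occur in every host that has a subgraph with minimum degree at least $Cn^{\delta}$, where $\delta$ is as small as we like. Every other host can be oriented with very small outdegrees. Second, however the tree is oriented, the pattern breaks into pieces that are each reachable from a single vertex and are joined in an outerplanar way. Each piece has only about $n$ possible images, so matrix multiplication solves the remaining problem.

The ingredients have precedents. Answering "yes" on dense hosts is a familiar step in finding even cycles [18]. Orientations of small outdegree were used for subgraph problems by Chiba and Nishizeki [6], and Bressan [3] introduced decompositions into reachability sets. Our density argument uses breadth-first layers as in Bondy and Simonovits [2], nested as in Kostochka and Pyber [11]. The patterns are a variant of the *layered wheels* of Sintiari and Trotignon [16]. Closest to ours is the construction of Chudnovsky, Fischer, Hajebi, Spirkl, and Walczak [7], in which the edges between layers form disjoint stars whose contraction leaves a series-parallel graph. We nest these stars into one deep tree, which lets us find such a contraction for every orientation.

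Section 2 states our results for the embedding problem, and Section 3 states them for movement problems. The formal definitions are in Section 4, and the proofs are in Sections 5 and 6.

## 2 Simplified Results

We first consider patterns without agents. Throughout, $f$ denotes a computable function that may change from one occurrence to the next. We let $\omega\in[2,3]$ be any constant such that two Boolean $n\times n$ matrices can be multiplied in time $O(n^\omega)$. A class is *hereditary* if it is closed under taking induced subgraphs.

**Theorem 2.1.** *For every $\varepsilon>0$, there is a decidable hereditary class $\mathcal W$ of bipartite graphs such that $\mathcal W$ has unbounded treewidth and $\mathrm{EMB}(\mathcal W)$ can be solved deterministically in time $f(|V(H)|)\cdot n^{\omega+\varepsilon}$ on $n$-vertex hosts.*

The theorem needs no complexity assumption and places no restriction on the host. The class contains connected graphs $H_2,H_3,\dots$ such that $H_w$ has treewidth at least $w$. For each fixed $w$, the exponent of $n$ is within $\varepsilon$ of the one known for detecting a triangle.

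Unless FPT = W[1], the closure property in Theorem 2.1 cannot be strengthened from induced subgraphs to all subgraphs:

**Theorem 2.2.** *If $\mathcal H$ is recursively enumerable, is closed under taking subgraphs, and has unbounded treewidth, then $\mathrm{EMB}(\mathcal H)$ is W[1]-hard.*

### 2.1 Applications of Simplified Results

**Example: PADDED PATTERNS** Add $f(|V(H_w)|)$ isolated vertices to each $H_w$, where $f$ is the function in Theorem 2.1. A host contains the padded pattern exactly when it has enough vertices and contains $H_w$. If it has enough vertices, then $f(|V(H_w)|)\le n$. Thus there is a class of unbounded treewidth whose embedding problem is solvable in polynomial time. □

**Example: FORMATION** Move $k=|V(H_w)|$ agents in a connected graph onto the vertices of a copy of $H_w$. Deciding whether one step per agent suffices is W[1]-hard [9, Theorem 2.2]. The conclusions of [9] ask whether such hardness extends to other natural questions. Here it does not extend to deciding whether the formation can be reached at all, which is FPT by Theorem 2.1.

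We can even minimize the maximum movement up to an additive error of $2k$. Among the vertices $x$ whose ball of radius $k$ contains $H_w$, choose one that minimizes the largest distance $\Delta(x)$ to an agent. Find a copy in this ball, by deleting edges for as long as a copy remains, and move the agents there. The cost is at most $\Delta(x)+k$. Every vertex $x^*$ of an optimal formation is a candidate for $x$ and has $\Delta(x^*)\le \mathrm{OPT}+k$. □

## 3 Main Results

In the general model of [9], agents have *main*, *facility*, or *obnoxious* colors. A solution places all $k$ main agents in a pattern of at most $\ell$ vertices, and the parameters are $k$ and $\ell$.

Fix the class $\mathcal W$ of Theorem 2.1, say for $\varepsilon=1$. We measure a pattern by its *reduced treewidth* (Definition 4.2). Informally, we may first remove parts of the pattern that belong to $\mathcal W$, impose no condition on agents, and are attached uniformly to the rest. Reduced treewidth is never larger than treewidth, so the following theorem contains the main theorem of [9].

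**Theorem 3.1.** *Let $\mathcal G$ be a regular multicolored graph property that is closed under edge addition and whose edge-deletion minimal graphs have bounded reduced treewidth. Assume, as in [9], that obnoxious agents with the same color and starting vertex have the same cost function. Then the movement problem for $\mathcal G$ can be solved in time $f(k,\ell)\cdot n^{O(1)}$.*

The extension is strict, and it shows that the extra hypothesis in the hardness theorem of [9] cannot be dropped unless FPT = W[1]:

**Corollary 3.2.** *There is a regular property, closed under edge addition, that has exactly one edge-deletion minimal graph $F_k$ with $k$ main agents for each $k\ge2$. The graph $F_k$ is connected and has treewidth at least $k$, and the movement problem is FPT for arbitrary cost functions.*

Uniqueness matters here: an algorithm cannot bypass the pattern of large treewidth by using a simpler one.

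### 3.1 Applications of Main Results

**Example: RENDEZVOUS** Move $k$ agents so that they form a path whose first vertex has a copy of $H_k$, disjoint from the path, in its neighborhood. Formally, there is one main color and no other color. The graph $F_k$ consists of a path $u_1\dots u_k$ with one agent on each vertex, a copy of $H_k$ without agents, and all edges between $u_1$ and this copy. Let $\mathcal G$ contain the graphs obtained from some $F_k$, $k\ge 2$, by adding edges.

This property is regular, and its minimal graphs are exactly the $F_k$. Removing $H_k$ leaves a path, so $F_k$ has reduced treewidth at most 1, although its treewidth is at least $k$. Theorem 3.1 applies, which proves Corollary 3.2. If we instead require an agent on every vertex of $F_k$, the problem becomes W[1]-hard [9, Theorem 3.2]. □

## 4 Model and Definitions

We recall the model of [9]. Fix finite sets of main, facility, and obnoxious colors. A *multicolored graph* has a multiset of colored pebbles (agents) on each vertex. A *property* $\mathcal G$ is a recursively enumerable set of multicolored graphs. It is *regular* if, for all $k$ and $\ell$, its members with at most $k$ main pebbles and at most $\ell$ vertices form a finite list computable from $k$ and $\ell$. A member is *edge-deletion minimal* if no other member arises from it by deleting edges.

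A multicolored graph *dominates* $F$ if some isomorphism to $F$ has the following property. Each vertex has, of each color, exactly as many main pebbles, at least as many facility pebbles, and at most as many obnoxious pebbles as its image.

**Definition 4.1.** *An instance of the* movement problem *consists of a multicolored graph $G$ with pebble set $P$, of which $k$ are main pebbles, a nonnegative cost $c_p(v)$ for moving each $p\in P$ to each vertex $v$, and integers $\ell$ and $C$. We must move the pebbles at total cost at most $C$ so that some set of at most $\ell$ vertices contains all main pebbles and induces a graph dominating a member of $\mathcal G$.*

Call a vertex of a pattern *vacant* if it imposes no condition on pebbles, that is, it holds no pebble and the set of obnoxious colors is empty.

**Definition 4.2.** *A $\mathcal W$-module of a multicolored graph $F$ is a nonempty set $M$ of vacant vertices such that $F[M]\in\mathcal W$ and all vertices of $M$ have the same set $N(M)$ of neighbors outside $M$. Given a possibly empty family of pairwise disjoint and nonadjacent $\mathcal W$-modules, the* torso *is obtained by deleting each module $M$ and making $N(M)$ a clique. The* reduced treewidth *of $F$ is the minimum treewidth of a torso.*

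Given a labeling $\chi:V(G)\to V(H)$, a *labeled copy* of $H$ is a homomorphism $\phi:H\to G$ with $\chi(\phi(v))=v$ for every $v$. Such a map is automatically injective. We use color coding in the following form, obtained by composing a perfect hash family with all permutations.

**Theorem 4.3** ([1, 13]). *Given sets $X$ and $V$, we can compute in time $f(|X|)\cdot|V|\log(2|V|)$ a family of $f(|X|)\log(2|V|)$ maps $V\to X$ such that every injection $X\to V$ has a left inverse in the family.*

## 5 Main Algorithm

In this section, we prove Theorems 2.1 and 3.1. We define the patterns, and then treat dense and sparse hosts separately.

### 5.1 The Patterns

Fix an integer $q\ge12/\varepsilon$. For $w\ge2$, let $N=2^w$ and $\rho=qwN$. The *level* $\nu(x)$ of $x\in\{1,\dots,N\}$ is the largest $j$ such that $2^j$ divides $x$. For $x<N$, let
$$r(x)=x+2^{\nu(x)}.$$
Then $r(x)\le N$, and $r(x)$ has a higher level than $x$. Hence the edges $\{x,r(x)\}$ form a tree $T_w$ on $\{1,\dots,N\}$.

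A *link* is a pair of consecutive numbers among those of a single level. There are $m=N-1-w$ links. For example, $T_3$ has the edges $12,34,56,78,24,68,48$, and the links are $13,35,57,26$.

The graph $H_w$ is obtained from $T_w$ by joining the two ends of each link by a new path. Its length is $3\rho$ or $3\rho+1$, whichever has the parity of the distance between the ends in $T_w$. Thus $H_w$ is connected and bipartite.

**Lemma 5.1.** *The treewidth of $H_w$ is at least $w$.*

*Proof.* The numbers of each level, together with the paths of their links, form a connected set. For $0\le j<i\le w$, the number $2^i-2^j$ has level $j$ and is adjacent in $T_w$ to $2^i$, which has level $i$. So these $w+1$ disjoint sets form a $K_{w+1}$ minor. □

Let $\mathcal W$ consist of all forests and all graphs isomorphic to an induced subgraph of some $H_w$. This class is hereditary. Every cycle of $H_w$ contains the entire path of a link, so an induced subgraph of $H_w$ with a cycle has more than $w$ vertices. Hence $\mathcal W$ is decidable. Moreover, for a member with a cycle, we can find a suitable $w$ and an induced copy in $H_w$ by brute force.

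### 5.2 Dense Hosts

A modest minimum degree already forces a copy of $H_w$.

**Lemma 5.2.** *Let $H$ be a bipartite graph with $h$ vertices, obtained from a tree $T$ by adding $m\ge1$ paths of length at least $3\rho$, each joining two distinct vertices of $T$ through new vertices. Let $\lambda\ge1$. Every nonempty graph with at most $\lambda^\rho$ vertices and minimum degree at least $2h(4\lambda)^{2m}$ contains $H$ as a subgraph.*

*Proof.* A maximum cut gives a bipartite subgraph $G_0$ with minimum degree at least $h(4\lambda)^{2m}$. We construct nonempty subgraphs $G_0\supseteq G_1\supseteq\dots\supseteq G_{2m}$ such that $G_s$ has minimum degree at least $h(4\lambda)^{2m-s}$.

Suppose that $G_{s-1}$ has been constructed, and let $\delta=h(4\lambda)^{2m-s+1}$. Choose a root $x_s$ in $G_{s-1}$. For $s\ge2$, choose it in the set $A_{s-1}$ defined below. Let $D_j$ be the set of vertices at distance $j$ from $x_s$ in $G_{s-1}$, and let $B_j=D_0\cup\dots\cup D_j$.

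Since $|B_\rho|\le\lambda^\rho$, there is an $i<\rho$ with $|B_{i+1}|\le\lambda|B_i|$. At least $\delta|B_i|/2$ edges meet $B_i$, and each joins $D_j$ to $D_{j+1}$ for some $j\le i$. Moreover,
$$\sum_{j=0}^{i}|D_j\cup D_{j+1}|\le 2|B_{i+1}|\le2\lambda|B_i|.$$
Thus, for some $j=j_s<\rho$, the graph induced by $D_j\cup D_{j+1}$ is nonempty and has at least $\delta/(4\lambda)$ edges per vertex. Repeatedly deleting vertices of degree less than $\delta/(4\lambda)$ leaves a nonempty subgraph, which we take as $G_s$. We have $j_s\ge1$, because $D_0\cup D_1$ induces a star and $\delta/(4\lambda)\ge h\ge2$.

Put $A_s=V(G_s)\cap D_{j_s}$ and $U_s=B_{j_s-1}$. Then:

(a) $A_s$ is nonempty and is the intersection of $V(G_s)$ with one side of $G_0$.

(b) Every $a\in A_s$ is joined to $x_s$ by a path of length exactly $j_s$ whose vertices other than $a$ lie in $U_s$.

(c) Any two distinct vertices of $A_s$ are joined by a path of length at most $2j_s$ whose interior lies in $U_s$.

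Here (c) follows from (b). Since $U_s\subseteq V(G_{s-1})\setminus V(G_s)$, the sets $U_1,\dots,U_{2m},V(G_{2m})$ are pairwise disjoint.

We now embed $H$. Every vertex we select will belong to the final copy. So whenever we need a new vertex, fewer than $h$ are in use, and every vertex of $G_{2m}$ has an unused neighbor in $G_{2m}$. First embed $T$ greedily in $G_{2m}$. Then add the paths one at a time. The $i$th path uses only unused vertices of $G_{2m}$ and the two sets $U_s$ and $U_{s+1}$, where $s=2i-1$.

Suppose that this path must have length $L$ and join the already selected vertices $u$ and $v$. If $v\in A_s$, let $v'=v$. Otherwise, let $v'$ be an unused neighbor of $v$ in $G_{2m}$, which lies in $A_s$ by (a). The root $x_{s+1}$ lies in $A_s\cap U_{s+1}$, and in particular differs from $v'$. By (c), there is a path $R$ from $v$ to $x_{s+1}$ whose interior lies in $U_s\cup\{v'\}$ and whose length $L'$ is at most $2\rho-1$.

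Let $g=L-L'-j_{s+1}$, which is positive. Starting at $u$, greedily build a path with $g$ edges through unused vertices of $G_{2m}$, and let $u'$ be its last vertex. As $H$ is bipartite, the path from $u$ to $v$ in the copy of $T$ has the parity of $L$. So there is a walk from $u'$ to $x_{s+1}$ in $G_0$ whose length has parity
$$g+L+L'\equiv j_{s+1}\pmod 2.$$
By (a) and (b), $u'\in A_{s+1}$, and there is a path of length $j_{s+1}$ from $u'$ to $x_{s+1}$ through $U_{s+1}$. The three paths together form a $u$–$v$ path of length $g+j_{s+1}+L'=L$. □

### 5.3 Sparse Hosts

The next lemma is where the particular tree $T_w$ is needed.

**Lemma 5.3.** *Suppose that we are given an $n$-vertex graph $G$, an orientation of $G$ with outdegrees at most $d$, where $d\ge1$, and a labeling $\chi:V(G)\to V(H_w)$. Then we can decide in time $f(w)\cdot(nd^w)^\omega$ whether $G$ has a labeled copy of $H_w$.*

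*Proof.* A labeled copy inherits an orientation of $T_w$ from $G$. We try all $2^{N-1}$ orientations. Fix one, and look for a labeled copy that maps the arcs of $T_w$ to arcs of $G$. The paths of the links may be oriented arbitrarily.

Arrange $1,\dots,N-1$ in a complete binary search tree with root $N/2$. This auxiliary tree is different from $T_w$. A number $x$ of level $j\ge1$ has *left child* $x^-=x-2^{j-1}$ and *right child* $x^+=x+2^{j-1}$, and the leaves are the odd numbers. We have
$$r(x^-)=x,\qquad r(x^+)=r(x).\tag{1}$$
The *preferred child* of $x$ is $x^-$ if the edge $\{x,r(x)\}$ is oriented from $x$ to $r(x)$, and is $x^+$ otherwise.

Joining each nonleaf to its preferred child partitions $\{1,\dots,N-1\}$ into downward paths, which we call *strands*. A strand $Y$ with top vertex $u$ has exactly one vertex on each of the levels $0,\dots,\nu(u)$. Let $\overline Y=Y\cup\{r(u)\}$, so that $|\overline Y|\le w+1$.

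**Claim 5.4.** *For every strand $Y$, we have $r(x)\in\overline Y$ for all $x\in Y$, and some vertex of $\overline Y$ reaches all of $\overline Y$ by directed paths in $T_w[\overline Y]$.*

*Proof.* Write $Y=\{x_j,x_{j-1},\dots,x_0\}$, where $x_i$ has level $i$, and put $Z_i=\{r(x_j),x_j,\dots,x_{i+1}\}$. We show, for $i=j,\dots,0$, that $r(x_i)$ belongs to $Z_i$ and reaches all of $Z_i$ inside $T_w[Z_i]$. This is trivial for $Z_j=\{r(x_j)\}$. Suppose that it holds for $i$.

- If $x_i\to r(x_i)$, then $x_i$ reaches all of $Z_i\cup\{x_i\}$. If $i>0$, then $x_{i-1}$ is the left child, so $r(x_{i-1})=x_i$ by (1).
- If $r(x_i)\to x_i$, then $r(x_i)$ reaches all of $Z_i\cup\{x_i\}$. If $i>0$, then $x_{i-1}$ is the right child, so $r(x_{i-1})=r(x_i)$ by (1).

For $i>0$, this is the induction step. For $i=0$, it completes the proof, since $Z_0\cup\{x_0\}=\overline Y$. □

Let $Q$ be the graph whose vertices are the strands, with two strands adjacent if a link has one end in each.

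**Claim 5.5.** *The graph $Q$ is outerplanar.*

*Proof.* Order the strands by their leaves. Distinct numbers of the same level have disjoint intervals of descendants, so the strands meeting a level meet it in this same order. Consequently, if a link on level $j$ joins two strands, then no strand between them meets level $j$.

Suppose that $Y_1<Y_2<Y_3<Y_4$, that a link on level $j$ joins $Y_1$ to $Y_3$, and that a link on level $j'$ joins $Y_2$ to $Y_4$. The strand $Y_2$ meets level $j'$ but not level $j$, so $j'<j$. The strand $Y_3$ meets level $j$ but not level $j'$, so $j<j'$. This is a contradiction. Thus, if we place the strands on a circle in this order, no two edges of $Q$ cross. □

We set up a binary constraint satisfaction problem with one variable $\alpha_Y$ for each strand $Y$. Its domain consists of the maps $\overline Y\to V(G)$ that respect the labels and send the arcs of $T_w[\overline Y]$ to arcs of $G$. By Claim 5.4, such a map is determined by the image of one vertex and at most $w$ choices of an outneighbor. So each domain has at most $nd^w$ elements and can be listed in time $f(w)\cdot nd^w$. There are two kinds of constraints.

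1. For each link $xy$, with $x\in Y$ and $y\in Y'$, the vertices $\alpha_Y(x)$ and $\alpha_{Y'}(y)$ must be the corresponding ends of a labeled copy of the path of this link. We tabulate this relation with $O(\rho)$ Boolean products of $n\times n$ matrices.

2. Let $Y$ be a strand with top vertex $u\ne N/2$. Let $x$ be the parent of $u$ in the search tree, and let $Y'$ be the strand containing $x$. By (1) and Claim 5.4, $r(u)\in\{x,r(x)\}\subseteq\overline{Y'}$. We require that $\alpha_Y(r(u))=\alpha_{Y'}(r(u))$.

In the second case, the sibling of $u$ lies in $Y'$ and forms a link with $u$. Hence every constraint lies on an edge of $Q$.

A labeled copy with the chosen orientation clearly gives a solution. Conversely, given a solution, define $\phi(x)=\alpha_Y(x)$ for $x\in Y$, and define $\phi(N)$ from the strand containing $N/2$. The second kind of constraint shows, by downward induction on the level of the top vertex, that every $\alpha_Y$ agrees with $\phi$ on all of $\overline Y$. Every edge of $T_w$ lies inside some $\overline Y$, so $\phi$ is a labeled copy of $T_w$. The first kind of constraint supplies the paths. Different vertices of $H_w$ have different labels, so no further disjointness condition is needed.

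To solve the instance, store one Boolean matrix for each edge of $Q$, and repeatedly eliminate a variable of degree at most 2. For degree 0, check that its domain is nonempty. For degree 1, filter the domain of its neighbor. For degree 2, multiply its two matrices to obtain a constraint between its neighbors, and intersect this with the existing constraint, if there is one. The constraint graph remains a minor of $Q$. By Claim 5.5, it is outerplanar, and so it always has a vertex of degree at most 2. There are fewer than $N$ eliminations, each taking time $O((nd^w)^\omega)$. □

### 5.4 Finding the Patterns

*Proof (of Theorem 2.1).* By Lemma 5.1, the class $\mathcal W$ has unbounded treewidth. Let $H\in\mathcal W$, and let $G$ be an $n$-vertex host. If $H$ is a forest, we try the labelings of Theorem 4.3. For each, we test for a labeled copy by pruning candidates from the leaves upward, in time $O(|V(H)|\,n^2)$.

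Otherwise, we identify $H$ with an induced subgraph of some $H_w$, where $w\le|V(H)|$. Put
$$h=|V(H_w)|,\qquad \lambda=\lceil n^{1/\rho}\rceil,\qquad d=2h(4\lambda)^{2m}.$$
Repeatedly remove from $G$ a vertex of current degree less than $d$, orienting its remaining edges away from it. If we get stuck with a nonempty graph, then $G$ contains $H_w$ by Lemma 5.2, and we answer "yes". Otherwise, we have oriented $G$ with outdegrees less than $d$.

Try each labeling $V(G)\to V(H)$ of Theorem 4.3. For every $z\in V(H_w)\setminus V(H)$, add a new vertex with label $z$, adjacent to all other vertices. Since $H$ is induced in $H_w$, the enlarged graph has a labeled copy of $H_w$ if and only if $G$ has a labeled copy of $H$. Orient the new edges toward new vertices. The enlarged graph has at most $n+h$ vertices and outdegrees at most $d+h$, and we apply Lemma 5.3 to it.

Since $2mw/\rho\le2/q\le\varepsilon/6$, we have
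$$(n+h)(d+h)^w\le f(w)\cdot n^{1+\varepsilon/6}.$$
As $\omega\le3$, each application takes time $f(w)\cdot n^{\omega+\varepsilon/2}$. Trying all the labelings adds a factor $f(w)\log(2n)$, which gives the claimed bound. □

### 5.5 Moving the Agents

*Proof (of Theorem 3.1).* If there is an obnoxious color, then no vertex is vacant, reduced treewidth equals treewidth, and the statement is Theorem 3.1 of [9]. So assume that there is none. Our treatment of the costs follows the color-coding argument of [9].

Subtract from each function $c_p$ its minimum, and adjust the budget accordingly. Using regularity, try every edge-deletion minimal $F\in\mathcal G$ with at most $\ell$ vertices and exactly $k$ main pebbles. Let $Z$ be the set of pebbles of $F$, and let $v_z$ be the vertex holding $z\in Z$. A *realization* of $F$ consists of an injective homomorphism $\phi:F\to G$ and a color-preserving injection $\sigma:Z\to P$. Its cost is
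$$\sum_{z\in Z}c_{\sigma(z)}(\phi(v_z)).$$
Every solution contains a realization of some such $F$ of no greater cost. Conversely, a realization gives a solution of the same cost. Indeed, $\sigma$ covers all main pebbles, the remaining facility pebbles can be sent to vertices of cost zero, and extra edges do no harm.

Let $t$ be the bound on reduced treewidth. By brute force, find modules $M_1,\dots,M_s$ of $F$ and a tree decomposition of their torso of width at most $t$. By Theorem 4.3, we can try pairs of labelings $\chi:V(G)\to V(F)$ and $\psi:P\to Z$ so that, for one pair, they are left inverses of the maps $\phi$ and $\sigma$ of an optimal realization.

For each pair, we map every torso vertex $v$ to a vertex $a\in\chi^{-1}(v)$. The cost of this choice is the sum, over all $z$ with $v_z=v$, of the least $c_p(a)$ among the pebbles $p\in\psi^{-1}(z)$ that have the color of $z$. The minimum of an empty set is infinite. We impose two kinds of constraints.

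1. The edges of $F$ between torso vertices are mapped to edges of $G$.
2. For each $i$, the vertices of $\chi^{-1}(M_i)$ that are adjacent to all images of $N(M_i)$ induce a graph containing $F[M_i]$.

Each $N(M_i)$ is a clique of the torso, so it has at most $t+1$ vertices and lies in a bag. Hence each constraint of the second kind can be tabulated with at most $n^{t+1}$ applications of Theorem 2.1. Dynamic programming over the tree decomposition then finds a cheapest feasible map in time $f(k,\ell)\cdot n^{O(t+1)}$.

The labelings keep the chosen vertices and pebbles distinct, and the modules are pairwise nonadjacent and hold no pebbles. Thus every feasible map of finite cost extends to a realization of that cost. For the correct pair of labelings, the optimal realization gives a feasible map of no greater cost. □

## 6 Main Hardness Proof

In this section, we prove Theorem 2.2. An instance of binary CSP on a graph $J$ has a finite domain $D$ and a relation $R_{uv}\subseteq D^2$ for each edge $uv$. It asks for an assignment $V(J)\to D$ that satisfies all the relations.

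**Theorem 6.1** (Grohe [10]). *Binary CSP, parameterized by $|V(J)|$, is W[1]-hard when $J$ ranges over any recursively enumerable class of unbounded treewidth.*

We apply this to the connected simple planar 3-regular graphs. In a subdivision of such a graph $J$, the path replacing an edge $e$ is called the *thread* of $e$, and its length is denoted by $L_e$.

**Lemma 6.2.** *Let $\mathcal H$ be closed under taking subgraphs and have unbounded treewidth. For every planar 3-regular graph $J$, the class $\mathcal H$ contains a subdivision of $J$ whose thread lengths are at least 20 and pairwise differ by at least 20.*

*Proof.* Let $t=(40|E(J)|)^2$. A *ladder* consists of two internally disjoint $a$–$b$ paths, called rails, and $t$ disjoint noncrossing edges between their interiors, called rungs. Replace each edge $uv$ of $J$ by a new ladder and the edges $ua$ and $bv$. The resulting graph is planar and has maximum degree 3. Every graph of sufficiently large treewidth contains it as a minor [15], and hence, by the degree bound, contains a subdivision of it. So $\mathcal H$ contains such a subdivision.

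Consider one subdivided ladder. For each $0\le i\le t$, there are two $a$–$b$ paths that use exactly the first $i$ rungs, one starting on each rail. Together, they use every rail edge once. The sum of their lengths therefore increases strictly with $i$. As there are $t+1$ different sums, the $a$–$b$ paths have more than $\sqrt t=40|E(J)|$ different lengths.

Now choose a path through each ladder in turn. The lower bound excludes 19 values of the thread length, and each earlier thread excludes at most 39. So a choice is always available. The chosen threads form a subgraph, which belongs to $\mathcal H$. □

*Proof (of Theorem 2.2).* Given a CSP instance on $J$, enumerate $\mathcal H$ until a subdivision $H$ as in Lemma 6.2 appears. This takes time depending only on $J$. Let $e_0$ be the edge with the shortest thread. Order the vertices of $J$ as $v_1,v_2,\dots$ so that $e_0=v_1v_2$ and every vertex after the first has an earlier neighbor.

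For each edge $e=uv$, with $u$ earlier than $v$, set
$$s(u,e)=\lfloor L_e/2\rfloor+c_e,\qquad s(v,e)=L_e-s(u,e).$$
Here $c_e\in\{1,2,3\}$ is chosen so that neither number is a thread length. Each of these two conditions excludes at most one value of $c_e$. Note that
$$s(u,e)>s(v,e)\ge L_e/2-3.\tag{2}$$

The host $G$ has a *hub* for every edge $e$ and every pair in $R_e$. Consider a vertex $v$ of $J$ and a choice of three hubs, one for each edge at $v$, that all give $v$ the same value. For each such choice, add a new vertex, called a *copy of $v$*. Join it to the chosen hub of each edge $e$ by a new path of length $s(v,e)$, called a *segment of $e$*. Every copy has degree exactly 3, and $G$ can be constructed in time $f(|V(J)|)\cdot|D|^{O(1)}$. A solution of the CSP clearly gives a subgraph isomorphic to $H$.

Conversely, let $\phi$ embed $H$ into $G$. The vertices of $J$ have degree 3 in $H$, so they are mapped to hubs or copies. Every thread is therefore mapped to a concatenation of whole segments, and by the choice of the $c_e$ there are at least two of them. We use the following observation.

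(∗) *If the image of the thread of $e'$ leaves an endpoint that is a copy along a segment of $e$, then $L_e\le L_{e'}$.*

Indeed, the image continues through the hub along a second segment of $e$. By (2), $L_{e'}\ge L_e-6$. Distinct thread lengths differ by at least 20, so (∗) follows.

We first locate the thread of $e_0$. By (2), any three segments have total length at least $3L_{e_0}/2-9>L_{e_0}$. Two segments that are not both segments of $e_0$ have total length at least $L_{e_0}+4$. So the image consists of two segments of $e_0$. They meet at a hub, and their lengths must be $s(v_1,e_0)$ and $s(v_2,e_0)$. Hence $v_1$ and $v_2$ are mapped to a copy of $v_1$ and a copy of $v_2$, in some order. If they were interchanged, then the shortest of the other four threads at $v_1$ and $v_2$ would start along a segment of an edge with a longer thread, contradicting (∗). Thus $\phi(v_1)$ is a copy of $v_1$.

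Now suppose that $\phi(u)$ is a copy of $u$. The three threads at $u$ use the three segments at $\phi(u)$. By (∗), and since the three thread lengths are distinct, each thread starts along a segment of its own edge. Let $e=uv$ with $v$ later than $u$. When the thread of $e$ reaches the hub, its remaining length is $s(v,e)<s(u,e)$. So it continues to a copy of $v$ and ends there.

By induction along the order, every vertex $v$ is mapped to a copy of $v$, and the images of the two ends of each edge $e$ are attached to a common hub of $e$. Giving each $v$ the value recorded by $\phi(v)$ satisfies all the relations. Theorem 6.1 completes the proof. □

## 7 Conclusions

Treewidth does not characterize the tractable embedding problems, even among hereditary classes, although it does among classes closed under taking subgraphs (assuming FPT ≠ W[1]). For movement problems, vacant vertices make some patterns of unbounded treewidth tractable. We have not determined the true boundary, and we do not claim that bounded reduced treewidth is necessary. The following questions remain.

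- Which classes $\mathcal H$ make $\mathrm{EMB}(\mathcal H)$ fixed-parameter tractable? A complete classification of movement problems must answer this.

- Does the embedding conjecture hold for patterns of bounded degree, or for planar patterns? The graphs $H_w$ have unbounded degree and large clique minors.

- Can patterns of arbitrarily large treewidth be detected in time $O(n^2)$, as even cycles can [18]?

- Is finding a minimum-weight copy W[1]-hard for every recursively enumerable class of unbounded treewidth? Lemma 5.2 finds a copy in a dense host, but gives no control over its weight.
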